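# Unbounded Orbits of Generic Lagrangian Systems on Hyperbolic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that on a closed hyperbolic manifold, and more generally on any closed manifold with acylindrically hyperbolic fundamental group, the $C^\infty$-generic time-periodic convex Lagrangian has orbits whose speed tends to infinity (Theorem A). Theorem B says that orbits of the generic system pass through the levels above the critical value in any prescribed order. The system is not assumed to be close to an integrable one or to a geodesic flow. This settles Mather's problem on unbounded orbits for these manifolds, which include all surfaces of negative Euler characteristic. The proof combines the quasi-geodesic property of minimizers, found by Boyland and Golé, with a quantitative form of a genericity theorem of Bernard and Contreras.

## Section 0: Introduction.

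An autonomous Lagrangian system conserves energy, so on a closed manifold each of its orbits has bounded speed. When the Lagrangian depends periodically on time, any confinement must come from the dynamics. With one degree of freedom such confinement can be robust, since invariant circles of the time-one map separate the phase space and survive perturbation. With more degrees of freedom invariant tori do not separate, and since Arnold's example [Ar] one expects typical systems to have no barriers. For convex Lagrangians the problem goes back to Mather's work on connecting orbits [Ma2]: does the generic time-periodic Lagrangian have an orbit whose speed tends to infinity?

The known results of this kind start from a special system. In Mather's acceleration theorem and its extensions ([BT], [DLS], [GT], [GL]), the dynamics at high speed is a small or slow perturbation of an autonomous flow that has hyperbolic periodic orbits with transverse connections. The variational theory of Arnold diffusion ([CY], [Be], [BKZ], [KZ]) gives a finite amount of drift in nearly integrable systems. In both cases the orbits are guided by invariant cylinders inherited from the special system. Generic transitivity of symplectic maps of closed manifolds is known in the $C^1$ topology [ABC], by methods that do not extend to smoother perturbations. As far as we know, there was no manifold on which the question had been answered affirmatively for the whole space of smooth Lagrangians.

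This paper answers it when the configuration manifold is hyperbolic. All that is needed is that the fundamental group be acylindrically hyperbolic [Os]. This holds for every non-elementary word hyperbolic group, and so for every closed manifold that carries a metric of negative curvature. It also holds for every nontrivial free product other than $\mathbb Z_2*\mathbb Z_2$.

Let $\mathcal L^r$ be the space of $C^r$ Lagrangians that satisfy Mather's standard conditions (Hypotheses 1.0), with the Whitney topology. Call a half-orbit *escaping* if its speed tends to infinity, and *oscillating* if its speed is unbounded but does not tend to infinity.

**Theorem A:** *Let $M$ be a closed connected manifold whose fundamental group is acylindrically hyperbolic, and let $2\le r\le\infty$. Every Lagrangian in a residual subset of $\mathcal L^r$ has an orbit with $\|\dot\gamma(t)\|\to\infty$ as $t\to\infty$. Moreover, the past and the future of an orbit can be prescribed independently to be bounded, oscillating or escaping.*

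The proof starts from an idea of Boyland and Golé [BG], who extended work of Morse [M]. By moving whole periods of time from one part of a curve to another, they showed that minimizers are quasi-geodesics. On a hyperbolic manifold minimizers therefore stay near geodesics. They used this to find compact invariant sets, and here it is used to travel between such sets. The minimizers that follow a closed geodesic are confined to a tube, and this tube takes the place of the invariant cylinder. Our orbits alternate between two tubes and gain a little speed at each passage.

The second theorem describes these orbits. A curve in the universal cover, defined between two integer times, is a *minimizer of level $e$* if it minimizes $\int(L+e)\,dt$ among curves with the same endpoints and any integer duration. Such curves exist when $e$ exceeds the critical value $c(L)$ of §1.2. The level is a substitute for the energy.

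**Theorem B:** *Let $M$ and $r$ be as in Theorem A. Every $L$ in a residual subset of $\mathcal L^r$ has the following property. Given numbers $E_i>c(L)$ and $T_i>0$ for $i\in\mathbb Z$, there are a solution $\gamma:\mathbb R\to\tilde M$ of the Euler-Lagrange equations and integers $t_i<t_{i+1}$ such that $\gamma|_{[t_i,t_{i+1}]}$ is a concatenation of minimizers, of duration at least $2$, whose levels lie between $E_i$ and $E_{i+1}$. The first of them has level $E_i$ and duration at least $T_i$.*

The main difficulty is to make the passages from one tube to the other isolated at *all* levels at once. Cheng and Yan [CY] met the same difficulty for a cylinder carrying a twist map. They overcame it by a dimension count, based on a Hölder estimate that comes from the ordering of invariant circles. We know nothing about the dynamics inside a tube, and no such ordering is available.

We use two random perturbations instead. After the first, only boundedly many minimizers of duration $\delta^{-q}$ in a tube can stay $\delta$ apart (Lemma 2.3). This is a quantitative version of the theorem of Bernard and Contreras [BC], itself an extension of [Mn1], that a generic Lagrangian has boundedly many ergodic minimizing measures in each cohomology class. It lets us replace an infinite passage by a curve of duration $O(\delta^{-q})$ with an error of order $\delta$. Only polynomially many variational problems then remain, and the second perturbation deals with all of them.

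## Section 1: Preliminaries.

This section fixes notation and collects the estimates on minimizers. For background see [Ma1].

### §1.1 Lagrangian systems.

Fix a Riemannian metric on $M$ and let $\nu=\dim M$. The universal cover is $\tilde M$, its distance is $d$, and $o\in\tilde M$ is a base point. The phase space is $P=TM\times S^1$, where $S^1=\mathbb R/\mathbb Z$.

**Standing Hypotheses 1.0:** *A Lagrangian is a $C^2$ function $L:P\to\mathbb R$ such that:*

*(a) $\partial^2L/\partial v^2$ is positive definite;*

*(b) $L(x,v,t)/\|v\|\to\infty$ as $\|v\|\to\infty$;*

*(c) all solutions of the Euler-Lagrange (E-L) equations are defined for all time.*

By (c), for each $R_0$ there is an $R>R_0$ such that no orbit crosses the shell $\{R_0\le\|v\|\le R\}$ in time $1$ or less. By compactness this persists under perturbations that are $C^2$-small on the shell. A sequence of such shells going to infinity implies (c). Hence $\mathcal L^r$ is open in $C^r(P)$ for the Whitney (strong) topology, and so it is a Baire space [Hi].

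### §1.2 Minimizers.

Curves are absolutely continuous and take values in $\tilde M$. A segment of a curve always begins and ends at distinct integer times. The *nodes* of $\gamma$ are its positions at integer times. We write $\hat\gamma(t)$ for the projection of $(\gamma(t),\dot\gamma(t),t)$ to $P$. The *action at level $e$* is
$$A_e(\gamma)=\int\big(L(\hat\gamma(t))+e\big)\,dt .$$
It is unchanged by deck transformations and by integer shifts of time.

Following [Mn2] and [CIPP], let $c(L)$ be the least $e$ for which $A_e\ge0$ on all closed segments in $\tilde M$. It is finite, and $|c(L)-c(L')|\le\sup|L-L'|$. For $e>c(L)$ let $\Phi_e(x,y)$ be the infimum of $A_e$ over all segments from $x$ to $y$. An *$e$-minimizer* is a curve each of whose segments realizes $\Phi_e$.

Part (a) of the next lemma is the version of [BG], Proposition 2.1, that we need. Its proof is short because the duration is free.

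**Lemma 1.1:** *Let $L$ be a Lagrangian and $I\subset(c(L),\infty)$ a compact interval. There are an open neighborhood $\mathcal V$ of $L$ in $\mathcal L^2$ and constants $R,\lambda,C$ such that the following hold for all Lagrangians in $\mathcal V$ and all $e\in I$.*

*(a) Any two points are joined by an $e$-minimizer. Every $e$-minimizer solves the E-L equations, has speed at most $R$, and is a $\lambda$-quasi-geodesic, that is,*
$$\lambda^{-1}|t-t'|-\lambda\le d(\gamma(t),\gamma(t'))\le\lambda|t-t'|+\lambda .$$

*(b) $\Phi_e$ is $C$-Lipschitz in each variable.*

*(c) Suppose $e_i\to e$ in $I$ and $L_i\to L'$ in $\mathcal V$, in the sense of $C^2$ convergence on compact sets. Then the corresponding functions $\Phi$ converge. If $\gamma_i$ are $e_i$-minimizers of $L_i$ whose domains exhaust $\mathbb R$, and $\gamma_i(0)$ is bounded, then a subsequence converges, $C^1$ on compact intervals, to an $e$-minimizer of $L'$.*

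**Proof:** Take $\mathcal V$ so small that its members differ from $L$ by at most $1$ and have critical value below $\min I-\theta$, for some $\theta>0$. Let $D=d(x,y)$. A geodesic traversed at speed at most $1$ gives $\Phi_e(x,y)\le C_1(D+1)$. If $\gamma$ goes from $x$ to $y$ in time $T$, closing it up with such a geodesic gives
$$A_e(\gamma)\ge\theta T-C_1(D+1).$$
So only durations $T\le2C_1(D+1)/\theta$ compete. By Tonelli's theorem [Ma1], the infimum is attained at a solution of the E-L equations. Its segments also realize $\Phi_e$, and the bound on $T$ applies to each of them.

By superlinearity the integrand of $A_e$ is at least $(C_1+1)\|v\|-C_2$. A minimizer of duration $1$ and length $l$ thus has $(C_1+1)l-C_2\le C_1(l+1)$, so its speed is at most $R_0=C_1+C_2$ at some time. After shrinking $\mathcal V$, the shell of §1.1 bounds its speed by $R$. This proves (a).

An endpoint of a minimizer can be moved a small distance $\delta$ by deforming the adjacent unit segment by $O(\delta)$ in $C^1$. This changes the action by $O(\delta)$, which gives (b). For (c), use the minimizers of each Lagrangian as competitors for the other, and apply the Arzelà-Ascoli theorem. ∎

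### §1.3 Hyperbolic geometry.

The hypothesis on $\pi_1(M)$ is used only through the following form of the stability of quasi-geodesics.

**Theorem 1.2:** *If $\pi_1(M)$ is acylindrically hyperbolic, it has a free subgroup $F$ on two generators $a,b$ with these properties. The map $g\mapsto go$ is a quasi-isometric embedding of $F$ in $\tilde M$. For each $\lambda$ there is a $\kappa$ such that any $\lambda$-quasi-geodesic from $go$ to $g'o$, with $g,g'\in F$, is within Hausdorff distance $\kappa$ of the image of the geodesic from $g$ to $g'$ in $F$.*

For a hyperbolic manifold this is the Morse lemma applied to a Schottky subgroup. In general, Dahmani, Guirardel and Osin [DGO] provide a hyperbolically embedded subgroup which is the product of $F$ and a finite group. Sisto [Si] shows that quasi-geodesics with endpoints in such a subgroup stay uniformly close to it. If the endpoints are only a bounded distance from $Fo$, the conclusion holds with a larger $\kappa$.

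We say that $\gamma:\mathbb R\to\tilde M$ *runs from $a$ to $b$* if its past and its future are at finite Hausdorff distance from $\{a^{-k}o\}_{k\ge0}$ and $\{b^ko\}_{k\ge0}$, respectively. Suppose that $\gamma$ is also a $\lambda$-quasi-geodesic. Join $a^{-k}o$ and $b^ko$ to their nearest points on $\gamma$. For large $k$ this gives a quasi-geodesic whose constant depends only on $\lambda$. Applying Theorem 1.2 to it, and then to its two halves, gives a closed ball $K$ about $o$, depending only on $\lambda$, such that after an integer shift of time
$$\gamma(0)\in K,\qquad\gamma((-\infty,0])\subset\bigcup_{k\ge0}a^{-k}K,\qquad\gamma([0,\infty))\subset\bigcup_{k\ge0}b^kK. \tag{1.1}$$
We then call $\gamma$ *normalized*. The *tubes* are $\mathcal T_a=\bigcup_{k\in\mathbb Z}a^kK$ and $\mathcal T_b=\bigcup_{k\in\mathbb Z}b^kK$.

### §1.4 Translation lengths and connections.

**Lemma 1.3:** *In the setting of Lemma 1.1 there are numbers $\ell_e(a)$, bounded and continuous in the Lagrangian and in $e$, such that:*

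*(a) $|\Phi_e(x,a^ky)-k\ell_e(a)|$ is uniformly bounded for $k\ge0$ and $x,y$ in any given compact set;*

*(b) $\Phi_e(x,a^kx)\ge k\ell_e(a)$ for all $x\in\tilde M$ and $k\in\mathbb Z$.*

*The same holds for $b$.*

**Proof:** Let $u_k=\Phi_e(o,a^ko)$. A minimizer from $o$ to $a^{k+l}o$ has a node a bounded distance from $a^ko$. Hence $u_k+u_l-C'\le u_{k+l}\le u_k+u_l$ for a uniform $C'$. So $\ell_e(a)=\lim u_k/k$ exists and $|u_k-k\ell_e(a)|\le C'$. This gives (a), boundedness and continuity.

For $k=0$, (b) follows from the definition of $c(L)$. For $k\neq0$ and $j\ge1$ we have $\Phi_e(x,a^{jk}x)\le j\,\Phi_e(x,a^kx)$. The left side is at least $jk\ell_e(a)-O(1)$. For $k>0$ this is (a), and for $k<0$ it follows from (a) and $\Phi_e(x,a^{jk}x)+\Phi_e(a^{jk}x,x)\ge0$. Now let $j\to\infty$. ∎

A *connection from $a$ to $b$ at level $e$* is a curve $\gamma$ that runs from $a$ to $b$ and satisfies
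$$A_e(\gamma|_{[t,t']})\le\Phi_e\big(a^{-k}\gamma(t),b^l\gamma(t')\big)-k\ell_e(a)-l\ell_e(b) \tag{1.2}$$
for all integers $t<t'$ and $k,l\ge0$. Taking $k=l=0$ shows that it is an $e$-minimizer. The other cases say that nothing is gained by extra turns along the tubes. In the situation of Lemma 1.1(c), a limit of normalized connections is a normalized connection.

## Section 2: Finiteness of connections.

### §2.1 All levels at once.

In this section $r$ is finite, and we fix $L\in\mathcal L^r$ and a compact interval $I\subset(c(L),\infty)$. These determine $\mathcal V$, $R$ and $K$. All perturbations are taken small enough to stay in $\mathcal V$, and constants are uniform over $\mathcal V$ and $I$.

**Proposition 2.1:** *There are functions $f$ of arbitrarily small $C^r$ norm, supported in $\{\|v\|\le R+1\}$, such that at every level $e\in I$ the Lagrangian $L+f$ has only finitely many normalized connections from $a$ to $b$.*

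### §2.2 An isolation lemma.

Let $\Omega=[-1,0]^{\mathbb N}$, with the product Lebesgue measure. The following is a variant of the isolation lemma of [MVV]. Random perturbations are used in a similar spirit in ergodic optimization [BZ].

**Lemma 2.2:** *Suppose each element $\gamma$ of a set of competitors has a cost*
$$A_s(\gamma)=A_0(\gamma)+\sum_is_iw_i(\gamma),\qquad s\in\Omega,$$
*where $A_0$ is bounded below, $w_i\ge0$ and $\sum_i\sup w_i<\infty$. Fix $\varepsilon,\mu>0$ and distinct indices $i_1,\dots,i_N$. Let $X$ be the set of $s$ for which there are competitors $\gamma_0,\dots,\gamma_N$, each of cost less than $\inf A_s+\varepsilon$, such that for $1\le j\le N$,*
$$w_{i_j}(\gamma_j)\ge\mu\qquad\text{and}\qquad w_{i_j}(\gamma_{j'})=0\quad\text{whenever } j'\ne j.$$
*Then $X$ has measure at most $(2\varepsilon/\mu)^N$.*

**Proof:** The function $Y(s)=\inf A_s$ is continuous, so $X$ is open. Let $s,s'\in X$ differ only in the coordinates $i_1,\dots,i_N$. The competitor $\gamma_0$ belonging to $s'$ has the same cost at $s$, so $Y(s)<Y(s')+\varepsilon$. The competitor $\gamma_j$ belonging to $s$ gives
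$$Y(s')<Y(s)+\varepsilon+w_{i_j}(\gamma_j)(s'_{i_j}-s_{i_j}).$$
Thus $s_{i_j}-s'_{i_j}<2\varepsilon/\mu$. By symmetry each slice of $X$ lies in a cube of side $2\varepsilon/\mu$, and Fubini's theorem finishes the proof. ∎

### §2.3 The main technical lemma.

An *$a$-block* is an $e$-minimizer in $\mathcal T_a$ that goes from $a^iK$ to $a^{i+k}K$ for some $i$ and some $k\ge0$. If its duration $n$ is large, Lemma 1.1(a) gives $n/C_3\le k\le C_3n$. Two $a$-blocks are *$\delta$-apart* if $d(a^jx,x')\ge\delta$ for every node $x$ of the first, every node $x'$ of the second, and every $j\in\mathbb Z$. The same definitions apply to $b$. From now on $\delta$ runs through small negative powers of $2$.

**Lemma 2.3:** *There are integers $m,q$ and Lagrangians $L_1$, with $L_1-L$ supported in $\{\|v\|\le R+1\}$ and arbitrarily $C^r$-small, that have the following property. For all sufficiently small $\delta$ and all $e\in I$, there are no $m$ $a$-blocks of $L_1$, of level $e$ and duration $n=\delta^{-q}$, that are pairwise $\delta$-apart. The same holds for $b$-blocks.*

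**Proof:** Choose a $\delta/8$-dense set $Z_\delta\subset M$ with $O(\delta^{-\nu})$ points. For $z\in Z_\delta$ choose a smooth function $f_{\delta,z}:P\to[0,1]$, of $C^r$ norm $O(\delta^{-r})$, which equals $1$ on
$$\{d(x,z)\le\delta/4,\ |t|\le\delta/(16R),\ \|v\|\le R\}$$
and is supported in
$$\{d(x,z)\le\delta/3,\ |t|\le\delta/(8R),\ \|v\|\le R+1\}.$$
A block that meets this support has a node whose projection to $M$ is at distance less than $\delta/2$ from $z$. Each node projecting within $\delta/8$ of $z$ contributes at least $\delta/(16R)$ to the integral of $f_{\delta,z}$ along the block.

Let $p=r+\nu+1$. Index the coordinates of $\Omega$ by the pairs $(\delta,z)$, and for a small $\eta>0$ put
$$L_s=L+\eta\sum_{\delta}\sum_{z\in Z_\delta}\delta^p\,s_{\delta,z}\,f_{\delta,z}.$$
The perturbation has $C^r$ norm $O(\eta)$. We show that $L_1=L_s$ works for almost every $s$.

Let $D$ bound the number of lifts of a point of $M$ that lie within distance $1$ of $K$. Put $m=6D$ and $q=2p+4\nu+3$. Suppose $L_s$ has $m$ $a$-blocks of level $e$ and duration $n=\delta^{-q}$ that are pairwise $\delta$-apart.

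For a given $z$, at most $D$ of the blocks meet the support of $f_{\delta,z}$. Indeed, each such block has a node which, once moved into $K$ by a power of $a$, is at distance less than $\delta/2$ from one of the $D$ lifts of $z$. Two blocks cannot use the same lift.

By the pigeonhole principle each block has a point $z\in Z_\delta$ for which the integral of $f_{\delta,z}$ along it is at least $c_1\delta^{\nu+1}n$, with $c_1>0$ uniform. Assign this function to the block. Join two blocks by an edge if one meets the support of the function assigned to the other. The resulting graph has average degree at most $2D-2$, so by Turán's theorem it has three mutually non-adjacent vertices. Call them $\gamma_0,\gamma_1,\gamma_2$, and let $z_1,z_2$ be the points assigned to the last two.

Choose $e'$ within $1/n$ of $e$ from a fixed grid of $O(n)$ points. Take as competitors all pairs $(\gamma,k)$, where $n/C_3\le k\le C_3n$ and $\gamma$ is a segment of duration $n$ from $K$ to $a^kK$. The cost is $A_{e'}(\gamma)/k$, computed for $L_s$. By Lemma 1.3(a), every competitor costs at least $\ell_e(a)-O(1/n)$, and suitable translates of our blocks cost at most $\ell_e(a)+O(1/n)$.

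So $s$ lies in a set $X$ of Lemma 2.2, with $N=2$, $\varepsilon=O(1/n)$ and $\mu=c_1\eta\,\delta^{p+\nu+1}/C_3$. For a given $\delta$ this set depends only on $e',z_1,z_2$. The union over these choices has measure
$$O\Big(n\,\delta^{-2\nu}\big(n\eta\,\delta^{p+\nu+1}\big)^{-2}\Big)=O(\delta/\eta^2).$$
The same estimate holds for $b$. It is summable over $\delta$, and the Borel-Cantelli lemma applies. ∎

### §2.4 Proof of Proposition 2.1.

Fix $L_1$, $m$ and $q$ as in Lemma 2.3. All connections in this proof are normalized and go from $a$ to $b$.

*Step 1: Separating the middle of a connection from its tails.* Let $H\subset P$ be the set of points $\hat\gamma(0)$, where $\gamma$ is a connection of $L_1$ at a level in $I$. Let $\Lambda\subset P$ be the union of the sets $\hat\gamma(\mathbb R)$, where $\gamma:\mathbb R\to\tilde M$ is a minimizer of $L_1$, at a level in $I$, that lies in $\mathcal T_a$ or in $\mathcal T_b$. Both sets are compact by Lemma 1.1(c).

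They are also disjoint. Otherwise some connection lies in a deck translate of a tube. There is then an $h\in\pi_1(M)$, conjugate to $a$ or $b$, such that all the points $a^{-k}o$ and $b^ko$, $k\ge0$, are a bounded distance from $\langle h\rangle o$. The deck action is proper, so two different powers of $a$ lie in the same coset $\langle h\rangle g$. Thus a nontrivial power of $a$ lies in $\langle h\rangle$, and likewise for $b$. These two powers commute, which is impossible in $F$.

Choose open sets with
$$H\subset U',\qquad\overline{U'}\subset U\subset\{\|v\|<R+1\},\qquad\overline U\cap\Lambda=\emptyset .$$
There is an integer $T$ such that every connection, at a level in $I$, of a Lagrangian sufficiently $C^2$-close to $L_1$ satisfies
$$\hat\gamma(0)\in U'\qquad\text{and}\qquad\hat\gamma(t)\notin U\ \text{ for }|t|\ge T. \tag{2.1}$$
The first assertion follows from Lemma 1.1(c). If the second failed, we could recenter a sequence of counterexamples, by integer time shifts and powers of $a$ or $b$, and obtain in the limit a point of $\overline U\cap\Lambda$. The parts $t\le-T$ and $t\ge T$ of a connection are its *tails*.

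*Step 2: The second perturbation.* Choose smooth functions $f_i\ge0$ supported in $U'$, such that at each point of $U'$ there are positive $f_i$ with arbitrarily small support. Scale them so that $\sum\|f_i\|_{C^r}$ is as small as we wish, and now put
$$L_s=L_1+\sum_is_if_i,\qquad s\in\Omega .$$
Then $L_s\le L_1$, with equality outside $U'$. By (2.1), the tails of a connection of $L_s$ are therefore minimizers of $L_1$.

For large $n$, each segment $\gamma|_{[t,t+n]}$ of the backward tail is an $a$-block. For if it moved backward along the tube, then $\gamma$, which comes from the far end of the tube, would have passed a bounded distance from $\gamma(t+n)$ before time $t$. This contradicts Lemma 1.1(a). Similarly, long segments of the forward tail are $b$-blocks.

Suppose that $L_s$ has infinitely many connections at some level $e\in I$. We will show that $s$ lies in a null set. Below, $A_e$, $\Phi_e$ and $\ell_e$ refer to $L_s$.

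An orbit in $P$ accounts for only finitely many connections. Indeed, if $\gamma$ and $g\gamma(\cdot+t)$ are both connections, then $|t|<T$ by (2.1), and $g\gamma(t)\in K$. So there are infinitely many connections lying on distinct orbits.

Let $\alpha(\gamma)\subset\tilde M/\langle a\rangle$ and $\omega(\gamma)\subset\tilde M/\langle b\rangle$ be the compact sets on which the nodes of $\gamma$ accumulate in the past and in the future. Among any $m$ of our connections, two have intersecting $\alpha$-sets. Otherwise, for small $\delta$, blocks taken far out in their tails would contradict Lemma 2.3. The same is true of the $\omega$-sets. By Ramsey's theorem there is an infinite subfamily in which any two $\alpha$-sets meet and any two $\omega$-sets meet. From it choose $\gamma_0,\dots,\gamma_N$, where
$$N=2\nu+3q+4 .$$

The compact arcs $\hat\gamma_j([-T,T])$ are disjoint. By (2.1) there are indices $i_1,\dots,i_N$ and a rational $\mu>0$ with
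$$\int_{-T}^Tf_{i_j}(\hat\gamma_j)\,dt\ge\mu,\qquad f_{i_j}\circ\hat\gamma_{j'}\equiv0\quad\text{for }j'\ne j. \tag{2.2}$$
These choices are made before $\delta$ is chosen.

*Step 3: Common endpoints.* Let $x,x',y\in K$. An *$a$-path from $x$ to $x'$* is a segment from $a^ix$ to $a^{i+k}x'$. Its *winding* is $k\in\mathbb Z$, and its *reduced action* is $A_e-k\ell_e(a)$. We define $b$-paths in the same way.

A *crossing from $x$ to $y$* is a segment from $a^{-k}x$ to $b^ly$. Its windings are $k,l\in\mathbb Z$, and its reduced action is $A_e-k\ell_e(a)-l\ell_e(b)$. The windings are regarded as part of the data. After a translation, an $a$-path can be attached to the beginning of a crossing and a $b$-path to its end, and reduced actions add. Let $\Psi(x,y)$ be the infimum of the reduced actions of crossings from $x$ to $y$.

We will assemble crossings from boundedly many pieces of connections whose ends match up to $O(\delta)$. The gaps are closed as in the proof of Lemma 1.1(b), at a total cost $O(\delta)$. Only unit segments of tails will be deformed, so for small $\delta$ the deformed segments stay outside $U'$.

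We need two facts about a connection $\gamma$.

(i) *If $x,x'\in K$ project into $\alpha(\gamma)$, there are $a$-paths from $x$ to $x'$ and from $x'$ to $x$ whose total winding is arbitrarily large and whose total reduced action is arbitrarily close to $0$. They are pieces of the backward tail, up to arbitrarily small deformations. The same holds for $\omega(\gamma)$ and $b$.*

To see this, take integers $t_i\to-\infty$ with $a^{k_i}\gamma(t_i)\to x$. The numbers $A_e(\gamma|_{[t_i,0]})-k_i\ell_e(a)$ are bounded by Lemma 1.3(a), so we may assume that they converge. The pieces $\gamma|_{[t_{i+1},t_i]}$ then have reduced action tending to $0$. If the sequence is sparse enough, their windings tend to infinity and they have interior nodes that tend to $x'$ modulo $a$. Cut them at these nodes.

(ii) *Suppose that $x,y\in K$ project into $\alpha(\gamma)$ and $\omega(\gamma)$. A segment of $\gamma$ that begins within $\delta$ of $a^{-k}x$ and ends within $\delta$ of $b^ly$ has reduced action at most $\Psi(x,y)+O(\delta)$.*

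Indeed, by (1.2) and Lemma 1.1(b), its reduced action exceeds by at most $O(\delta)$ that of any crossing from $x$ to $y$ with windings at least $k$ and $l$. By (i), the windings of any crossing can be raised at an arbitrarily small cost. In particular $\Psi(x,y)$ is finite.

Now fix $x,y\in K$ projecting into $\alpha(\gamma_0)$ and $\omega(\gamma_0)$. For $0\le j\le N$ choose $x_j,y_j\in K$ projecting into $\alpha(\gamma_0)\cap\alpha(\gamma_j)$ and $\omega(\gamma_0)\cap\omega(\gamma_j)$. Apply (i) to $\gamma_0$. It gives $a$-paths from $x$ to $x_j$ and back, with reduced actions $u,u'$, and $b$-paths from $y_j$ to $y$ and back, with reduced actions $v,v'$, where $u+u'\le\delta$ and $v+v'\le\delta$. The return paths show that
$$\Psi(x_j,y_j)\le u'+\Psi(x,y)+v'.$$

Take a segment of $\gamma_j$ from $x_j$ to $y_j$ as in (ii), containing $\gamma_j|_{[-T-1,T+1]}$. Attach to it the path from $x$ to $x_j$ and the path from $y_j$ to $y$. The result is a crossing $\sigma_j$ from $x$ to $y$ whose reduced action is at most
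$$u+\Psi(x_j,y_j)+v+O(\delta)\le\Psi(x,y)+O(\delta). \tag{2.3}$$
It consists of $\gamma_j|_{[-T-1,T+1]}$ and four pieces of tails. So far we have no bound on its duration.

*Step 4: Shortening.* Let $n=\delta^{-q}$. Consider one of the pieces that come from backward tails, before any gaps are closed. Cut it into consecutive blocks $B_1,B_2,\dots$ of duration $n$ and a remainder of duration less than $n$.

Select $B_1$. After selecting $B_i$, let $B_{i'}$ be the last block that is not $\delta$-apart from $B_i$, so that $i'\ge i$, and select $B_{i'+1}$ next, if it exists. The selected blocks are pairwise $\delta$-apart and are blocks of $L_1$. By Lemma 2.3 there are fewer than $m$ of them.

For each selected $B_i$ with $i'\ge i+2$, take nodes $z$ of $B_i$ and $z'$ of $B_{i'}$ with $d(a^kz,z')<\delta$ for some $k$. Delete the segment between them, and translate the part of the crossing that precedes it by $a^k$. This lowers the winding by $k$. By Lemmas 1.3(b) and 1.1(b), the deleted segment has action at least $k\ell_e(a)-C\delta$. So the reduced action increases by at most $O(\delta)$.

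After these deletions the piece has duration at most $(2m+1)n$. Treat the other three pieces in the same way, using $b$ and translating the later part in the case of forward tails. Then close the gaps.

We obtain crossings $\sigma_0,\dots,\sigma_N$ from $x$ to $y$, of duration $O(n)$, whose reduced actions are still at most $\Psi(x,y)+O(\delta)$. They have bounded speed and pass through $K$, so their windings are $O(n)$. The part of $\hat\sigma_j$ in $U'$ is the same as that of $\hat\gamma_j$, so each $f_i$ has the same integral along $\sigma_j$ as along $\gamma_j$.

*Step 5: Counting.* Replace $x$ and $y$ by nearby points $\bar x,\bar y$ of a fixed $\delta$-dense subset of $K$ with $O(\delta^{-\nu})$ points, and move the ends of the $\sigma_j$ accordingly. Replace $e,\ell_e(a),\ell_e(b)$ by the nearest points $\bar e,\bar\ell,\bar\ell'$ of a fixed grid of mesh $\delta/n$. The number of possible choices of $(\bar x,\bar y,\bar e,\bar\ell,\bar\ell')$ is
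$$O(\delta^{-2\nu-3(q+1)})=O(\delta^{1-N}).$$

For each choice, take as competitors the crossings from $\bar x$ to $\bar y$ whose duration and windings $k,l$ obey the bounds of Step 4. The cost is $A_{\bar e}-k\bar\ell-l\bar\ell'$. The set of competitors does not depend on $s$, and the cost has the form required in Lemma 2.2, with $w_i$ the integral of $f_i$.

For our $s$, the cost differs from the reduced action by $O(\delta)$. So every competitor costs at least $\Psi(x,y)-O(\delta)$, while the $\sigma_j$ cost at most $\Psi(x,y)+O(\delta)$. By (2.2) and Lemma 2.2, $s$ lies in a set of measure
$$O\big(\delta^{1-N}(\delta/\mu)^N\big)=O(\delta/\mu^N)$$
that depends only on $\delta$, $\mu$ and $i_1,\dots,i_N$.

This holds for every small $\delta$, so $s$ lies in a null set determined by $\mu$ and the indices. There are countably many such null sets. For $s$ outside their union, $f=L_s-L$ is as required. ∎

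## Section 3: Orbits that change level.

We now join minimizers of slightly different levels. The construction by constrained minimization follows the tradition of [Ma2], [Bs], [CY] and [Be].

### §3.1 Definitions.

A *gate from $a$ to $b$ at level $e$* is a bounded open set $O\subset\tilde M$ such that every connection from $a$ to $b$ at that level has a node in $O$ and no node on $\partial O$. Gates from $b$ to $a$ are defined by exchanging the letters.

If there are only finitely many normalized connections, their nodes form a locally finite set, and a ball about $o$ of suitable large radius is a gate. A normalized connection can be in $\overline O$ only at bounded times. So by Lemma 1.1(c), a gate remains a gate for all nearby levels and all $C^2$-nearby Lagrangians.

For $g\in\{a,b\}$ and a positive integer $N$, let
$$S^g_{e,N}(x,y)=\min_{k\ge N}\Big(\Phi_e(x,g^ky)-k\ell_e(g)+\frac kN\Big).$$
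By Lemma 1.3(a) only finitely many $k$ compete, locally uniformly. Thus $S^g_{e,N}$ is continuous in $(e,x,y)$.

**Lemma 3.1:** *Let $O$ be a gate from $a$ to $b$ at every level of a compact interval $J\subset(c(L),\infty)$, and let $Q\subset\tilde M$ be compact. There is an $N^*$ such that for all $N,N'\ge N^*$ there is a $\beta>0$ with the following property. If $e,e'\in J$, $|e-e'|\le\beta$ and $x_-,x_+\in Q$, then the minimum over $\overline O$ of*
$$x\mapsto S^a_{e,N}(x_-,x)+S^b_{e',N'}(x,x_+) \tag{3.1}$$
*is not attained on $\partial O$.*

**Proof:** For fixed $N,N'$, the difference between the minima over $\partial O$ and over $\overline O$ is continuous in $(e,e',x_-,x_+)$. By compactness it suffices to treat $e=e'$.

Consider all segments from $a^{-k}x_-$ to $b^lx_+$, with $k\ge N$ and $l\ge N'$. Give them the cost
$$A_e-k\ell_e(a)-l\ell_e(b)+k/N+l/N' .$$
By Theorem 1.2, a minimizer with these endpoints has a node a bounded distance from $o$, and its two halves follow the two tubes. By Lemma 1.3(a) its cost is $k/N+l/N'+O(1)$. So the least cost is attained, and we call the segments attaining it *optimal*. The function (3.1) is everywhere at least this cost, with equality exactly at the interior nodes of optimal segments. We must therefore show that for large $N,N'$ every optimal segment has a node in $O$ and none on $\partial O$.

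Suppose this fails along a sequence with $N,N'\to\infty$. Put the node near $o$ at time $0$. A subsequence of the levels converges in $J$, and the segments converge to a curve that runs from $a$ to $b$.

Let $\gamma$ be one of the segments, and let $k,l\ge0$. Translate the part of $\gamma$ before time $t$ by $a^{-k}$ and the part after time $t'$ by $b^l$, and join the two by a minimizer. The new segment is admissible, so $\gamma$ satisfies (1.2) up to an error $k/N+l/N'$. The limit is therefore a connection, and it has a node in $O$ and none on $\partial O$. Our segments meet $\overline O$ only at bounded times, so they eventually have the same property. This is a contradiction. ∎

### §3.2 Proof of Theorem B.

Let $I$ be a compact interval with rational endpoints. The set $\mathcal U_I=\{L\in\mathcal L^r:c(L)<\min I\}$ is open. Its members that have a gate from $a$ to $b$ at every level of $I$ form an open subset, by §3.1 and the compactness of $I$.

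For finite $r$ this subset is dense in $\mathcal U_I$ by Proposition 2.1. For $r=\infty$, a neighborhood of $L$ contains all $L+f$ with $f$ smooth, supported in $\{\|v\|\le R+2\}$, and small in some $C^{r'}$ norm. Apply Proposition 2.1 with this $r'$ and then smooth $f$. The gates survive, since they are stable under $C^2$-small changes.

The same reasoning applies with $a$ and $b$ exchanged. Thus, outside a countable union of nowhere dense sets, $L$ has gates in both directions at every level above $c(L)$. Fix such an $L$.

Let $J_i$ be the closed interval between $E_i$ and $E_{i+1}$. Cover it by finitely many compact intervals, on each of which a single gate serves in each direction. Choose them so that their interiors still cover $J_i$. Let $Q_i$ be a compact set containing all the gates chosen for $J_{i-1}$, $J_i$ and $J_{i+1}$. Let $N_i^*$ be the largest of the numbers that Lemma 3.1 gives for $Q_i$ and the gates of $J_i$.

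Choose $N_i\ge\max(N^*_{i-1},N^*_i)$. By the speed bound we may also require that a minimizer with level in $J_i$, going from $Q_i$ to $a^kQ_i$ or $b^kQ_i$ with $k\ge N_i$, has duration at least $\max(T_i,2)$.

Now choose levels $e_j$, $j\in\mathbb Z$, and strictly increasing indices $j(i)$, so that $e_{j(i)}=E_i$ and $e_j$ moves through $J_i$ in small steps for $j(i)\le j\le j(i+1)$. Let $g_j=a$ for even $j$ and $g_j=b$ for odd $j$. Put
$$S_j=S^{g_j}_{e_j,N_i}\qquad\text{for } j(i)\le j<j(i+1).$$
For $j(i)<j\le j(i+1)$, let $O_j$ be one of the gates of $J_i$ from $g_{j-1}$ to $g_j$ whose interval contains $e_{j-1}$ and $e_j$. For each $i$ only finitely many gates occur, together with the pairs $(N_i,N_i)$ and $(N_i,N_{i+1})$. So we can take the steps in $J_i$ so small that Lemma 3.1 applies at every $j$.

Minimize $\sum_{|j|\le n}S_j(x_j,x_{j+1})$ over the compact space $\prod_j\overline{O_j}$, and take a limit point as $n\to\infty$. We obtain points $x_j$, each of which minimizes $S_{j-1}(x_{j-1},\cdot)+S_j(\cdot,x_{j+1})$ over $\overline{O_j}$. By Lemma 3.1, $x_j\in O_j$.

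The value $S_j(x_j,x_{j+1})$ is realized by an $e_j$-minimizer from $x_j$ to $g_j^{k_j}x_{j+1}$. After deck transformations and integer time shifts, these minimizers fit together into a curve $\gamma:\mathbb R\to\tilde M$.

It remains to check that $\gamma$ has no corners. Keep the integers $k_j$ and the durations fixed, so that the terms involving the levels are constant. Since $x_j$ is an interior minimum, the two pieces meeting there minimize $\int L\,dt$ under all small variations that fix their outer endpoints. By the first variation formula, $\partial L/\partial v$ has the same value on both sides of the junction. By convexity so does the velocity. Hence $\gamma$ solves the E-L equations. Let $t_i$ be the time at which piece $j(i)$ begins. ∎

### §3.3 Proof of Theorem A.

On a compact interval of levels, minimizers have bounded speed by Lemma 1.1. We claim that the least speed on an $e$-minimizer of duration at least $2$ tends to infinity with $e$.

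Suppose the speed is at most $V$ at some time. By completeness it is at most some $V'$, depending only on $L$ and $V$, on a segment of duration $2$ containing that time. This segment has action at least $2e+2\min L$. The same path run twice as fast has action at most $e+\max\{L:\|v\|\le2V'\}$. Minimality therefore bounds $e$ in terms of $V$, which proves the claim.

Now apply Theorem B. The future of $\gamma$ is bounded if $E_i$ is eventually constant, and it is escaping if $E_i\to\infty$. It is oscillating if $E_{2i}$ is constant and $E_{2i+1}\to\infty$. The past is governed in the same way by the $E_i$ with $i<0$. ∎

**Remarks:**

Some perturbation is necessary, as autonomous systems show. Our second perturbation depends on the velocity, because $H$ and $\Lambda$ are disjoint in $P$ while their projections to $M\times S^1$ may overlap. So the proof does not give genericity with respect to potentials alone, as in [Mn1], and it gives no rate of growth for the speed. For the special systems that they treat, the acceleration theorems cited in the Introduction give information of both kinds.

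Theorem 1.2 has no analog for abelian groups. The argument therefore does not cover Mather's problem on tori.
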